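\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{innermain}{Theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnermain{#1}\innermain}{\endinnermain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\st}{\mathfrak{st}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Higman embedding theorems for algebras]{Finitely presented wreath products and Higman embedding theorems for algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely presented versions of matrix wreath products. They give a form of Higman's embedding theorem for associative algebras that changes the growth only by the factor $n^{12}$. We deduce Higman's embedding theorem for Lie algebras over any field, with subexponential growth preserved. In \S\ref{S6}, we determine which real numbers $\geq 14$ are Gelfand-Kirillov dimensions of finitely presented algebras.
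\end{abstract}

\maketitle

\section{Main Results}\label{S1}

G. Higman \cite{Hi} showed that a finitely generated group lies in a finitely presented group exactly when it is recursively presented. V.~Ya. Belyaev \cite{Be} carried this over to associative algebras, and Yu.~Bahturin and A. Olshanskii \cite{BO} made the embedding undistorted. These theorems put no bound on the growth of the larger algebra.

Growth can be controlled if the larger object only has to be finitely generated. For groups, this is due to L. Bartholdi and A. Erschler \cite{BE}. For algebras, A. Alahmadi, H. Alsulami, S.~K. Jain, and E. Zelmanov \cite{AAJZ}, \cite{AAJZ2} achieved it with matrix wreath products; see also \cite{GZ}. Their construction stores the given algebra in one infinite row of a matrix.

In \S\ref{S2}, \ref{S3}, we show that such a row can be pinned down by finitely many relations.

The ground field $F$ is arbitrary. Associative algebras have an identity element, but embeddings need not preserve it. An associative or Lie algebra is \underline{recursively presented} if it has a finite or countable list of generators and a recursively enumerable set of defining relations, whose coefficients are given as integer polynomials in finitely many fixed scalars $\lambda_1,\dots,\lambda_s\in F$. Over a finitely generated field this is the usual notion, since denominators can be cleared.

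If a finite dimensional subspace $V$ generates an algebra $A$, then $V^n$ is the span of all products of at most $n$ elements of $V$, and $g_A(n)=\dim_FV^n$. We write $f\preceq g$ if $f(n)\leq Kg(Kn)$ for some $K$ and all $n\geq1$, and $f\sim g$ if $f\preceq g\preceq f$. The growth of $A$ is subexponential if $g_A(n)^{1/n}\to1$, and $GK\dim A=\limsup\log g_A(n)/\log n$. By $M_\infty(A)$ we mean the algebra of countably infinite matrices over $A$ with finitely many nonzero entries.

In \S\ref{S4}, we treat associative algebras.

\begin{mainthm}{4.1}
Let $A\neq(0)$ be a finitely generated recursively presented associative algebra. There is a finitely presented algebra $C$ that contains $M_\infty(A)$ as a left ideal and has growth
\[g_C(n)\sim n^{12}g_A(n).\]
\end{mainthm}

Thus a finitely generated algebra lies in a finitely presented algebra of finite Gelfand-Kirillov dimension if and only if it is recursively presented and has finite Gelfand-Kirillov dimension. Moreover, among functions with $ng(n)\sim g(n)$, finitely presented algebras and recursively presented algebras have the same growth types.

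\begin{mainthm}{4.2}
Every recursively presented associative algebra $A$ embeds in a finitely presented algebra $C$. If all finitely generated subalgebras of $A$ have subexponential growth, then $C$ can be chosen of subexponential growth.
\end{mainthm}

The first assertion here is essentially Belyaev's theorem; the point is the second.

In \S\ref{S5}, we turn to Lie algebras. G.~P. Kukin \cite{Ku} published a Lie analog of Higman's theorem. A gap in the proof was reported by O.~Kharlampovich and M. Sapir \cite{KS}, and the question has since been treated as open. E. Chibrikov \cite{Ch} reduced it to relations of a special form. We know of no complete proof in print.

\begin{mainthm}{5.1}
Every recursively presented Lie algebra embeds in a finitely presented Lie algebra. A finitely generated Lie algebra has such an embedding only if it is recursively presented.
\end{mainthm}

\begin{mainthm}{5.2}
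A recursively presented Lie algebra embeds in a finitely presented Lie algebra of subexponential growth if and only if all its finitely generated subalgebras have subexponential growth.
\end{mainthm}

The proofs pass through Steinberg Lie algebras. Their finite presentability is due to E. Zelmanov and Z. Zhang \cite{ZZ}, and is the analog of a theorem of S. Krsti\'c and J. McCool \cite{KM} on groups. We also use the calculus of C. Kassel and J.-L. Loday \cite{KL}. We include proofs of what we need from these papers. The remaining obstacle is a central extension, which we split by an Eilenberg swindle that costs only a factor $n^2$ in growth.

W. Borho and H. Kraft \cite{BK} realized every real number $\geq2$ as the Gelfand-Kirillov dimension of a finitely generated algebra. Finitely presented examples of nonintegral dimension were found by A.~Ya. Belov and I.~A. Ivanov \cite{BI}. In \S\ref{S6}, we find all the possible values from $14$ on.

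\begin{mainthm}{6.1}
For a real number $\alpha\geq14$, the following are equivalent:
\begin{enumerate}
\item $\alpha$ is the Gelfand-Kirillov dimension of a finitely presented associative $F$-algebra;
\item $\alpha$ is the Gelfand-Kirillov dimension of a finitely presented Lie $F$-algebra;
\item $\alpha=\limsup\limits_{m\to\infty}\,\inf\limits_k q(m,k)$ for a computable function $q:\N^2\to\mathbb{Q}$.
\end{enumerate}
\end{mainthm}

\section{Finitely presented wreath products}\label{S2}

Let $\N=\{0,1,2,\dots\}$ and let
\[T=\langle u,v\mid vu=1\rangle\]
be the Toeplitz algebra. It has the basis $u^iv^j$, $i,j\geq0$. It acts faithfully on the vector space with basis $\N$: the element $u$ moves each basis vector one step up, and $v$ moves it one step down and kills the initial one. The element $u^kv^k$ is the projection onto the ray $[k,\infty)$, and $u^kv^k-u^{k+1}v^{k+1}$ is the projection onto the point $k$.

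Fix a finite nonempty set $Q$ of \underline{states} and an integer $r\geq1$. Put
\[X=Q\times\N^r,\qquad B=M_Q(F)\otimes T^{\otimes r}.\]
The algebra $B$ is finitely presented. It acts faithfully on the space with basis $X$, so we regard it as an algebra of $X\times X$ matrices. It contains all matrix units $E_{\xi\eta}$.

For $\xi\in X$, let $|\xi|$ be the sum of its $r$ numerical coordinates. Fix a point $o\in X$ with $|o|=0$, and put $e=E_{oo}$. Let $V\subset B$ be spanned by $1$, by $M_Q(F)$, and by the $r$ copies of $u$ and $v$. Then
\begin{equation}\label{eqV}
\dim V^n\leq|Q|^2(n+1)^{2r},\qquad V^ne\subseteq\sum_{|\xi|\leq n}FE_{\xi o}\subseteq V^{n+1}e.
\end{equation}

Let $P=F\langle x_1,\dots,x_m\rangle$ be a free algebra, $m\geq0$. Adjoin to $B$ new generators $x_1,\dots,x_m,c$, subject to
\[x_i=ex_ie,\qquad c=ec,\qquad ce=e.\]
Call the resulting algebra $\cW$. We map $P$ to $e\cW e$ by $1\mapsto e$, $x_i\mapsto x_i$.

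Let $C$ be a homomorphic image of $\cW$ in which $e\neq0$. Define
\[\gamma_C:X\to eCe,\qquad\gamma_C(\xi)=cE_{\xi o}.\]
Give $x_i$ the weight $1$ and $\gamma_C(\xi)$ the weight $|\xi|+1$. Let $W_n\subseteq eCe$ be spanned by $e$ and by all products of these elements of total weight $\leq n$. The algebra $C$ is generated by $U=V+Fc+\sum_iFx_i$.

\begin{lemma}\label{Lgrowth}
We have $U^ne\subseteq V^nW_n$ and
\[\dim U^n\leq3|Q|^3(n+1)^{3r}\dim W_n.\]
\end{lemma}
\begin{proof}
The argument follows \cite[\S3]{AAJZ}. The space $U^n$ is spanned by $V^n$ and by products
\[b_0y_1b_1\cdots y_kb_k,\qquad y_j\in\{c,x_1,\dots,x_m\},\quad b_j\in V^{n_j},\]
where $k\geq1$ and $k+\sum n_j\leq n$. Since $y_j=ey_j$, we may insert $e$ after each of $b_0,\dots,b_{k-1}$. By \eqref{eqV}, $cb_je$ is a combination of elements $\gamma_C(\xi)$ with $|\xi|\leq n_j$. Also $x_ib_je=x_ieb_je\in Fx_i$. So $y_jb_je\in W_{n_j+1}$ in all cases. It follows that $U^ne\subseteq V^nW_n$ and
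\[U^n\subseteq V^n+(V^ne)W_nV^n+(V^ne)W_ncV^n.\]
Now apply \eqref{eqV}.
\end{proof}

Next we describe representations of $\cW$. Let $\pi:P\to A$ be a unital homomorphism and let $\gamma:X\to A$ be a map with $\gamma(o)=1$. Let $c_\gamma$ be the $X\times X$ matrix with entries $\gamma(\xi)$ in the row $o$ and zeros in all other rows. The assignments
\[b\mapsto b\quad(b\in B),\qquad x_i\mapsto\pi(x_i)E_{oo},\qquad c\mapsto c_\gamma\]
define a homomorphism $\rho_\gamma$ from $\cW$ to the algebra of column-finite $X\times X$ matrices over $A$. It takes $cE_{\xi o}$ to $\gamma(\xi)E_{oo}$. This is the matrix form of the wreath product of \cite{AAJZ}, taken with respect to the $B$-module with basis $X$.

We now introduce relations that constrain $\gamma$.

A \underline{cell} is a set $K=\{q\}\times I_1\times\dots\times I_r\subseteq X$ in which every $I_l$ is a point or a ray. A \underline{shift} of $K$ is a map $\sigma:K\to X$ that replaces $q$ by a fixed state and adds a fixed vector of $\mathbb{Z}^r$ to the numerical coordinates. The matrices
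\[p_K=\sum_{\xi\in K}E_{\xi\xi},\qquad b_\sigma=\sum_{\xi\in K}E_{\sigma\xi,\xi}\]
belong to $B$. Indeed, $p_K$ is a tensor product of projections described above, and $b_\sigma$ is obtained from $p_K$ by multiplying on the left by a matrix unit of $M_Q(F)$ and by powers of the copies of $u$ and $v$.

A \underline{rule} is a condition
\begin{equation}\label{eqrule}
\gamma(\xi)=a_1\gamma(\sigma_1\xi)+\dots+a_k\gamma(\sigma_k\xi)\quad\text{for all }\xi\in K,
\end{equation}
where $K$ is a cell, the $\sigma_l$ are shifts of $K$, and $a_l\in P$. We allow $k=0$. Let $\cR$ be a finite system of rules. A \underline{solution of $\cR$ over $\pi:P\to A$} is a map $\gamma:X\to A$ that satisfies $\gamma(o)=1$ and all the rules, with $a_l$ read as $\pi(a_l)$.

Let $C(\cR)$ be the quotient of $\cW$ by the relations
\begin{equation}\label{eqrel}
cp_K=a_1cb_{\sigma_1}+\dots+a_kcb_{\sigma_k},
\end{equation}
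one for each rule \eqref{eqrule} of $\cR$. This algebra is finitely presented.

\begin{lemma}\label{Lsol}
Let $C=C(\cR)$.
\begin{enumerate}
\item The map $\gamma_C$ is a solution of $\cR$ over $P\to eCe$.
\item For every solution $\gamma$ of $\cR$, the homomorphism $\rho_\gamma$ factors through $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\gamma_C(o)=ce=e$. If $\xi\in K$, then $p_KE_{\xi o}=E_{\xi o}$ and $b_\sigma E_{\xi o}=E_{\sigma\xi,o}$. Multiplying \eqref{eqrel} on the right by $E_{\xi o}$ therefore gives \eqref{eqrule} for $\gamma_C$. This proves (1).

Under $\rho_\gamma$, both sides of \eqref{eqrel} become matrices supported on $\{o\}\times K$. Their entries at $(o,\xi)$ are the two sides of \eqref{eqrule}. This proves (2).
\end{proof}

\section{Recursive presentations and systems of rules}\label{S3}

In this section, we replace a recursively enumerable set of relations by a finite system of rules. Counter machines have long been used to build finitely presented algebras; see \cite{KS}. For us it is essential that the rules determine \emph{every} value of $\gamma$, since undetermined values would be extra generators in Lemma \ref{Lgrowth}. We arrange this by adding a clock to the machine.

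A \underline{three-counter machine} has a finite set of states $Q_0$, with one instruction for each state. An instruction either increases one counter and passes to a prescribed state, or tests one counter, decreases it if it is positive, and passes to a state depending on the result of the test. The instructions define a map $\tau$ of $Q_0\times\N^3$ to itself.

We use the following form of Minsky's theorem \cite[Chapters 11, 14]{Mi}. \emph{For every recursively enumerable set $\Sigma\subseteq\N$ there are a three-counter machine and states $q_0,q_*$ such that}
\begin{equation}\label{eqMinsky}
\Sigma=\{n\mid\tau^t(q_0,0,0,0)=(q_*,n,j,k)\text{ for some }t,j,k\}.
\end{equation}
To obtain this form, take a machine with many counters that runs forever and lists $\Sigma$ in its first counter. Then replace all the other counters by two, using Minsky's coding by prime powers.

\begin{proposition}\label{Prules}
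Let $A=P/I$ be recursively presented on the generators $x_1,\dots,x_m$. There are a finite system of rules $\cR$, with $r=4$, and a map $\gamma:X\to P$ with the following properties.
\begin{enumerate}
\item $\deg\gamma(\xi)\leq|\xi|+1$ for all $\xi\in X$.
\item The system $\cR$ has a solution over a unital homomorphism $\pi:P\to A'$ if and only if $\pi(I)=(0)$. In that case $\pi\gamma$ is the only solution.
\end{enumerate}
\end{proposition}
\begin{proof}
We first encode polynomials by numbers. Let $a_1,\dots,a_{D-1}$ be the list $x_1,\dots,x_m,\lambda_1,\dots,\lambda_s,-1$. Throughout the proof, $d$ denotes a nonzero digit, $1\leq d\leq D-1$. Define $\mu,\varphi:\N\to P$ by
\begin{align*}
\mu(Dn+d)&=a_d\mu(n),&\mu(Dn)&=1,\\
\varphi(Dn+d)&=\varphi(n),&\varphi(Dn)&=\varphi(n)+\mu(n)\quad(n\geq1),
\end{align*}
and $\varphi(0)=0$. Suppose that the base $D$ digits of $n$, read from the lowest, form the string $0w_10w_2\cdots0w_k$, where the $w_l$ are nonempty strings of nonzero digits. Then $\varphi(n)$ is the sum of the $k$ products of elements $a_d$ spelled by $w_1,\dots,w_k$. Every defining relation of $A$ can be written effectively as such a sum. Hence $I$ is generated by $\varphi(\Sigma)$ for a recursively enumerable set $\Sigma$.

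Choose a machine satisfying \eqref{eqMinsky}. Let $Q$ consist of $Q_0$ and five new states $O,M,M',S,S'$, and put $o=(O,0,0,0,0)$. We abbreviate $\gamma(q,i,j,k,t)$ to $\gamma(q;i,t)$ when $j,k$ are arbitrary and the same throughout a formula. The system $\cR$ consists of the following rules.

\medskip
\noindent(R1) $\gamma(O,\mathbf n+\mathbf e)=\gamma(O,\mathbf n)$ for $\mathbf n\in\N^4$ and each unit vector $\mathbf e$.

\smallskip
\noindent(R2) For $Z\in\{M,S\}$,
\begin{gather*}
\gamma(Z;i+D,t)=\gamma(Z;i,t+1),\\
\gamma(Z';i,t+1)=\gamma(Z';i+1,t),\qquad\gamma(Z';i,0)=\gamma(Z;i,0).
\end{gather*}

\noindent(R3) $\gamma(M;d,t)=a_d\gamma(M';0,t)$ and $\gamma(M;0,t)=\gamma(O;0,t)$.

\smallskip
\noindent(R4) $\gamma(S;d,t)=\gamma(S';0,t)$, $\gamma(S;0,0)=0$, and
\[\gamma(S;0,t)=\gamma(S';0,t)+\gamma(M';0,t)\quad\text{for }t\geq1.\]

\noindent(R5) $\gamma(\kappa,t+1)=\gamma(\tau\kappa,t)$ for $\kappa\in Q_0\times\N^3$.

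\smallskip
\noindent(R6) $\gamma(q_*;i,0)=\gamma(S;i,0)$, and $\gamma(q;i,0)=0$ for $q\in Q_0\setminus\{q_*\}$.

\smallskip
\noindent(R7) $\gamma(q_0,0,0,0,t)=0$.
\medskip

Each item is a finite set of rules of the form \eqref{eqrule}. In (R5) there are one or two rules for each instruction.

Define $\gamma:X\to P$ by $\gamma(O;i,t)=1$ and
\begin{align*}
\gamma(M;i,t)&=\mu(i+Dt),&\gamma(M';i,t)&=\mu(i+t),\\
\gamma(S;i,t)&=\varphi(i+Dt),&\gamma(S';i,t)&=\varphi(i+t).
\end{align*}
For $\kappa\in Q_0\times\N^3$, put $\gamma(\kappa,t)=\varphi(n)$ if $\tau^t\kappa$ has the form $(q_*,n,j,k)$, and $\gamma(\kappa,t)=0$ otherwise. By substitution, $\gamma$ satisfies (R1)--(R6).

Conversely, let $\gamma'$ be any solution of (R1)--(R6) over $\pi$. By (R1), $\gamma'$ equals $1$ in the state $O$. By (R2),
\[\gamma'(Z;i,t)=\gamma'(Z;i+Dt,0),\qquad\gamma'(Z';i,t)=\gamma'(Z;i+t,0).\]
Now (R3) and (R4) say that the sequences $\gamma'(M;n,0)$ and $\gamma'(S;n,0)$ obey the recursions that define $\mu$ and $\varphi$. Finally, (R5) and (R6) determine $\gamma'$ in the states of $Q_0$. Thus $\gamma'=\pi\gamma$.

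By \eqref{eqMinsky}, the map $\pi\gamma$ satisfies (R7) exactly when $\pi\varphi(n)=0$ for all $n\in\Sigma$. This proves (2).

The degrees of $\mu(n)$ and $\varphi(n)$ do not exceed the number of base $D$ digits of $n$. In the definition of $\gamma(\xi)$ they are evaluated only at numbers $n\leq D|\xi|<D^{|\xi|+1}$. For the states of $Q_0$ this holds because a counter increases by at most $t$ in $t$ steps. This proves (1).
\end{proof}

We also record the easy direction of Higman's theorem.

\begin{lemma}\label{Leasy}
Let $A$ be a recursively presented associative or Lie algebra.
\begin{enumerate}
\item Every finitely generated subalgebra of $A$ is recursively presented, on any finite generating set.
\item The true statements of the form ``the monomials $w_1,\dots,w_l$ in the generators span a subspace of $A$ of dimension $\leq N$'' are recursively enumerable.
\end{enumerate}
\end{lemma}
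\begin{proof}
Choose a finitely generated subfield $F_0\subseteq F$ that contains the coefficients of the relations and, in (1), of the generators of the subalgebra. Then $A=F\otimes_{F_0}A_0$, where $A_0$ has the same presentation over $F_0$. So all linear dependences among the products in question follow from dependences over $F_0$. A finitely generated field is computable. Hence these dependences can be enumerated by listing the consequences of the defining relations. This gives (2) and, after clearing denominators, (1).
\end{proof}

\section{Associative Algebras}\label{S4}

\begin{proof}[Proof of Theorem 4.1]
By Lemma \ref{Leasy} (1), we may write $A=P/I$ as in Proposition \ref{Prules}. Take $\cR$ and $\gamma$ from that proposition, and put $C_0=C(\cR)$.

By Lemma \ref{Lsol} (1), the system $\cR$ has a solution over $P\to eC_0e$. So this homomorphism kills $I$, and $\gamma_{C_0}(\xi)$ is the image of $\gamma(\xi)$. The system also has a solution over $P\to A$. By Lemma \ref{Lsol} (2), we get a homomorphism $\rho$ from $C_0$ to matrices over $A$ that takes the image of $f\in P$ to $(f+I)E_{oo}$. Therefore the kernel of $P\to eC_0e$ is exactly $I$. We identify $A$ with the image.

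By Proposition \ref{Prules} (1), $W_n$ is the image in $A$ of the polynomials of degree $\leq n$. Lemma \ref{Lgrowth} and \eqref{eqV} give
\begin{equation}\label{eqC0}
\dim U^n\preceq n^{12}g_A(n),\qquad\dim U^ne\preceq n^4g_A(n),
\end{equation}
and also
\begin{equation}\label{eqCe}
C_0e=\bigoplus_{\xi\in X}E_{\xi o}A.
\end{equation}
The sum is direct, as we see by applying $\rho$.

The map $aE_{\xi\eta}\mapsto E_{\xi o}aE_{o\eta}$ is a homomorphism $M_\infty(A)\to C_0$. It is injective, since its composition with $\rho$ is the identity. Its image is $\sum_\eta C_0eE_{o\eta}$, by \eqref{eqCe}, and this is a left ideal.

It remains to make the growth exact. Let $Z=F[z_1,\dots,z_8]$, and consider the triangular algebra
\[C=\begin{pmatrix}C_0&C_0e\otimes_FZ\\0&Z\end{pmatrix}.\]
It is obtained from $C_0\times Z$ by adjoining one generator $h=e\otimes1$ with the relations $h=eh=h1_Z$. Hence $C$ is finitely presented. Left ideals of $C_0$ are left ideals of $C$.

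Let $Y$ be the span of $1_Z,z_1,\dots,z_8$ and put $U_1=U+Y+Fh$. Then
\[U_1^n\subseteq U^n+Y^n+(U^ne)hY^n,\]
so $g_C(n)\preceq n^{12}g_A(n)$ by \eqref{eqC0}. On the other hand, $U_1^{3n+2}$ contains
\[\bigoplus_{|\xi|\leq n}E_{\xi o}W_n\otimes Y^n,\]
which has dimension $|Q|\binom{n+4}{4}\binom{n+8}{8}g_A(n)$. Thus $g_C(n)\sim n^{12}g_A(n)$.
\end{proof}

\begin{proof}[Proof of Theorem 4.2]
We use an effective form of the sparse placement of generators in \cite{AAJZ}, \cite{AAJZ2}. Let $y_1,y_2,\dots$ be the generators of $A\neq(0)$; if there are finitely many, add zeros. Let $0<n_1<n_2<\cdots$ be a computable sequence.

Apply the construction of \S\ref{S2} with $|Q|=1$, $r=1$, $m=0$, so that $X=\N$. Let $A_1$ be the quotient of $\cW$ by two families of relations. The first consists of $cE_{n0}=0$ for all $n\geq1$ outside the sequence. The second consists of the defining relations of $A$, with $cE_{n_k0}$ in place of $y_k$ and $e$ in place of $1$. Then $A_1$ is finitely generated and recursively presented.

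There is a homomorphism $A\to eA_1e$ with $y_k\mapsto cE_{n_k0}$. Define $\gamma:\N\to A$ by $\gamma(0)=1$, $\gamma(n_k)=y_k$, and $\gamma(n)=0$ for all other $n$. Then $\rho_\gamma$ factors through $A_1$ and takes the image of $a\in A$ to $aE_{00}$. So $A$ embeds in $A_1$. By Theorem 4.1, $A_1$ embeds in a finitely presented algebra of growth $n^{12}g_{A_1}(n)$.

Now suppose that the finitely generated subalgebras of $A$ have subexponential growth. It suffices to choose the sequence so that $A_1$ has subexponential growth. Let $g_k(n)$ be the dimension of the span of the words of length $\leq n$ in $y_1,\dots,y_k$. Put $n_1=1$. Given $n_k$, run the enumeration of Lemma \ref{Leasy} (2) until it confirms
\[g_k(n)\leq2^{n/k}\]
for some $n>n_k$, and let $n_{k+1}$ be this $n$. The search stops because $g_k$ is subexponential.

For $n=n_{k+1}$, the elements $y_{k+1},y_{k+2},\dots$ have weight greater than $n$. So $\dim W_n\leq g_k(n)$, and Lemma \ref{Lgrowth} gives
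\[\dim U^n\leq3(n+1)^32^{n/k}.\]
The function $\dim U^n$ is submultiplicative, so $(\dim U^n)^{1/n}$ converges. The last inequality shows that the limit is $1$.
\end{proof}

\section{Lie Algebras}\label{S5}

For an associative algebra $R$, let $R^{(-)}$ be its commutator Lie algebra. The \underline{Steinberg Lie algebra} $\st(R)$ is generated by symbols $X_{ij}(a)$, where $1\leq i\neq j\leq5$ and $a\in R$. The symbols are linear in $a$ and satisfy
\begin{align}
[X_{ij}(a),X_{jk}(b)]&=X_{ik}(ab)&&\text{if }i\neq k,\label{st1}\\
[X_{ij}(a),X_{kl}(b)]&=0&&\text{if }j\neq k,\ i\neq l.\label{st2}
\end{align}
There is a homomorphism $\theta:\st(R)\to M_5(R)^{(-)}$ that takes $X_{ij}(a)$ to $aE_{ij}$.

\begin{lemma}[cf.\ \cite{ZZ}]\label{Lfp}
If $R$ is finitely presented, then so is $\st(R)$.
\end{lemma}
\begin{proof}
Assume first that $R=P$ is free. Let $L_n$ be the Lie algebra generated by symbols $X_{ij}(w)$, where $w$ is a word of length $|w|\leq n$, subject to \eqref{st1} and \eqref{st2} for words $a,b$ with $|a|+|b|\leq n$. The empty word is allowed. Each $L_n$ is finitely presented, and $\st(P)$ is their direct limit. We show that $L_n\to L_{n+1}$ is an isomorphism for $n\geq2$. To construct its inverse, we find the generators and verify the relations of $L_{n+1}$ inside $L_n$.

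First, \eqref{st2} holds in $L_n$ for nonempty words with $|a|+|b|=n+1$. By symmetry, we may assume that $a=a'a''$ with $a',a''$ nonempty. Choose an index $s\notin\{i,j,k,l\}$. Then $X_{ij}(a)=[X_{is}(a'),X_{sj}(a'')]$, and both entries of this bracket commute with $X_{kl}(b)$.

Next, let $|w|=n+1$ and $i\neq j$. Write $w=abc$ with $a,c$ nonempty, and let $i,j,k,l$ be distinct. We know that $X_{ik}(a)$ commutes with $X_{lj}(c)$. So
\begin{align*}
[X_{ik}(a),X_{kj}(bc)]&=[X_{ik}(a),[X_{kl}(b),X_{lj}(c)]]\\
&=[[X_{ik}(a),X_{kl}(b)],X_{lj}(c)]=[X_{il}(ab),X_{lj}(c)].
\end{align*}
Taking $b$ empty, and then arbitrary, we see that $[X_{ik}(w'),X_{kj}(w'')]$ depends neither on $k$ nor on the factorization $w=w'w''$ into nonempty words. Call this element $X_{ij}(w)$. Then \eqref{st1} holds for nonempty words of total length $n+1$.

There remain the relations between $X_{ij}(w)$, $|w|=n+1$, and $X_{kl}(1)$. Write $X_{ij}(w)=[X_{is}(w'),X_{sj}(w'')]$ with $s\notin\{i,j,k,l\}$. If $j\neq k$ and $i\neq l$, then $X_{kl}(1)$ commutes with both entries. If $l=i$ and $k\neq j$, it commutes with the second entry, and
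\[[X_{ki}(1),X_{ij}(w)]=[X_{ks}(w'),X_{sj}(w'')]=X_{kj}(w).\]
The case $k=j$, $l\neq i$ is symmetric. Therefore $\st(P)\cong L_2$.

Now let $R=P/(f_1,\dots,f_t)$. Factor $\st(P)$ by the finitely many elements $X_{ij}(f_l)$. By \eqref{st1}, the set of $a\in P$ for which all $X_{ij}(a)$ vanish in the quotient is an ideal of $P$. So the quotient is $\st(R)$.
\end{proof}

Put $H_{ij}(a,b)=[X_{ij}(a),X_{ji}(b)]=-H_{ji}(b,a)$. Expanding
\[[[X_{ik}(a),X_{kj}(b)],X_{ji}(c)]\]
by the Jacobi identity, we get, for distinct $i,j,k$,
\begin{equation}\label{eqH}
H_{ij}(ab,c)=H_{ik}(a,bc)+H_{kj}(b,ca).
\end{equation}
The matrix $\theta(H_{ij}(a,b))=abE_{ii}-baE_{jj}$ is diagonal. If its diagonal entries are $h_1,\dots,h_5$, then
\begin{equation}\label{eqact}
[H_{ij}(a,b),X_{kl}(c)]=X_{kl}(h_kc-ch_l).
\end{equation}
For $\{k,l\}\neq\{i,j\}$, this follows from \eqref{st1}, \eqref{st2}, and the Jacobi identity. The other case reduces to this one if we write $X_{kl}(c)=[X_{ks}(c),X_{sl}(1)]$.

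\begin{lemma}\label{Lstgrowth}
If $R$ is finitely generated, then $g_{\st(R)}(n)\sim g_R(n)$.
\end{lemma}
\begin{proof}
Let $V\ni1$ be a finite dimensional generating subspace of $R$, and put $\mathcal V=\sum X_{ij}(V)$. By \eqref{st1}, $X_{ij}(V^n)\subseteq\mathcal V^n$. So $\mathcal V$ generates $\st(R)$, and applying $\theta$ gives $\dim V^n\leq\dim\mathcal V^n$.

By \eqref{st1}, \eqref{st2}, \eqref{eqact}, and induction on $n$,
\[\mathcal V^n\subseteq\sum_{i,j}X_{ij}(V^n)+\sum_{i,j}\sum_{p+q\leq n}H_{ij}(V^p,V^q).\]
Using \eqref{eqH} with $a\in V$ and induction on $p$, we see that the second sum lies in $\sum_{i,j}H_{ij}(V,V^n)$. Hence $\dim\mathcal V^n\leq20(1+\dim V)\dim V^n$.
\end{proof}

For $a,b\in R$ and $j\neq1$, put
\[\langle a,b\rangle=H_{1j}(a,b)-H_{1j}(1,ba).\]
Then $\theta\langle a,b\rangle=[a,b]E_{11}$.

\begin{lemma}[cf.\ \cite{KL}]\label{Lsymbols}
The element $\langle a,b\rangle$ does not depend on $j$, and
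\begin{enumerate}
\item $\langle a,bc\rangle=\langle ab,c\rangle+\langle ca,b\rangle$,
\item $[\langle a,b\rangle,\langle c,d\rangle]=\langle[a,b],[c,d]\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $1,j,k$ be distinct. By \eqref{eqH}, both
\[H_{1j}(a,b)-H_{1k}(a,b)\quad\text{and}\quad H_{1j}(1,ba)-H_{1k}(1,ba)\]
are equal to $H_{kj}(1,ba)$. This proves the independence of $j$.

Again by \eqref{eqH}, $H_{kj}(b,ca)=H_{1j}(b,ca)-H_{1k}(1,bca)$. Hence
\begin{equation}\label{eqcyc}
\begin{split}
\langle ab,c\rangle&=H_{1k}(a,bc)+H_{kj}(b,ca)-H_{1j}(1,cab)\\
&=\langle a,bc\rangle+\langle b,ca\rangle.
\end{split}
\end{equation}
For any distinct $i,j,k$, we have $H_{ij}(a,1)-H_{ik}(a,1)=H_{kj}(1,a)$. Interchanging $j$ and $k$ shows that $H_{kj}(1,a)=-H_{jk}(1,a)=H_{kj}(a,1)$. Thus $\langle a,1\rangle=0$ for all $a$. Now \eqref{eqcyc} with $c=1$ gives $\langle a,b\rangle=-\langle b,a\rangle$, and (1) follows.

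Put $z=[a,b]$ and $H=H_{12}$. By \eqref{eqact}, the bracket with $\langle a,b\rangle$ takes $X_{12}(c)$ to $X_{12}(zc)$ and $X_{21}(d)$ to $-X_{21}(dz)$. Therefore
\begin{align*}
[\langle a,b\rangle,\langle c,d\rangle]&=H(zc,d)-H(c,dz)-H(z,dc)+H(1,dcz)\\
&=\langle zc,d\rangle-\langle c,dz\rangle-\langle z,dc\rangle.
\end{align*}
By \eqref{eqcyc}, the right hand side is $\langle z,cd\rangle-\langle z,dc\rangle$. This proves (2).
\end{proof}

The copy $RE_{11}$ of $R^{(-)}$ need not lie in the image of $\theta$, and a subalgebra of that image need not lift to $\st(R)$. Both difficulties disappear after tensoring with the Toeplitz algebra.

\begin{proposition}\label{Psplit}
The map $\sigma(a)=\langle av,u\rangle$ is an embedding of $R^{(-)}$ in $\st(R\otimes_FT)$.
\end{proposition}
\begin{proof}
Here $R$ and $T$ are viewed as commuting subalgebras of $R\otimes_FT$. Put $\varepsilon=1-uv$, a nonzero idempotent. For $a\in R$ we have $[av,u]=a\varepsilon$. So $\theta\sigma(a)=a\varepsilon E_{11}$, and $\sigma$ is injective.

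Let $a,b\in R$. By both parts of Lemma \ref{Lsymbols},
\[[\sigma(a),\sigma(b)]=\langle a\varepsilon,b\varepsilon\rangle=\langle ab\varepsilon,\varepsilon\rangle+\langle a\varepsilon,b\rangle.\]
The first summand vanishes, because
\[\langle ab\varepsilon,\varepsilon\rangle=\langle ab\varepsilon,\varepsilon\varepsilon\rangle=2\langle ab\varepsilon,\varepsilon\rangle.\]
To compute the second, we expand $\langle av,bu\rangle=\langle av,ub\rangle$ in two ways by Lemma \ref{Lsymbols} (1):
\[\langle abv,u\rangle+\langle auv,b\rangle=\langle a,b\rangle+\langle bav,u\rangle.\]
Thus
\[\langle a\varepsilon,b\rangle=\langle a,b\rangle-\langle auv,b\rangle=\langle[a,b]v,u\rangle=\sigma([a,b]),\]
and $\sigma$ is a homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem 5.1]
Let $L$ be a recursively presented Lie algebra. Its universal enveloping algebra $U(L)$ has the same generators and relations, so it is recursively presented. By Theorem 4.2, $U(L)$ embeds in a finitely presented algebra $C$. The Poincar\'e-Birkhoff-Witt theorem and Proposition \ref{Psplit} give embeddings
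\[L\hookrightarrow U(L)^{(-)}\hookrightarrow C^{(-)}\hookrightarrow\st(C\otimes_FT).\]
The algebra $C\otimes_FT$ is finitely presented. By Lemma \ref{Lfp}, so is $\st(C\otimes_FT)$. The second assertion of the theorem is Lemma \ref{Leasy} (1).
\end{proof}

\begin{proof}[Proof of Theorem 5.2]
The condition is clearly necessary. Suppose that it holds for $L$. M.~K. Smith \cite{Sm} proved that the universal enveloping algebra of a finitely generated Lie algebra of subexponential growth has subexponential growth. Every finite subset of $U(L)$ lies in $U(L')$ for a finitely generated subalgebra $L'\subseteq L$. So, by Theorem 4.2, the algebra $C$ in the preceding proof can be chosen of subexponential growth. By Lemma \ref{Lstgrowth}, the growth of $\st(C\otimes_FT)$ is $\preceq n^2g_C(n)$, which is subexponential.
\end{proof}

\begin{remark*}
Suppose that $L\subseteq A^{(-)}$, where $A$ is a finitely generated recursively presented associative algebra. The same argument embeds $L$ in a finitely presented Lie algebra of Gelfand-Kirillov dimension at most $GK\dim A+14$. We do not know whether every finitely generated recursively presented Lie algebra of finite Gelfand-Kirillov dimension lies in a finitely presented Lie algebra of finite Gelfand-Kirillov dimension.
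\end{remark*}

\section{Finitely presented algebras of prescribed Gelfand-Kirillov dimension $\alpha\geq14$}\label{S6}

\begin{lemma}\label{Lbeta}
Let $\beta=\limsup_m\inf_kq(m,k)$, where $q:\N^2\to\mathbb{Q}$ is computable, and suppose that $0\leq\beta\leq1$. Then there is a $2$-generated recursively presented associative algebra of Gelfand-Kirillov dimension $2+\beta$.
\end{lemma}
\begin{proof}
We use a monomial algebra of the kind considered in \cite{BK}. Replacing $q$ by $\max(0,\min(1,q))$ does not change $\beta$, so assume that $0\leq q\leq1$. Put $\beta_m=\inf_kq(m,k)$ and
\[\Delta=\{2^m+j-1\mid m\geq0,\ j\in\N,\ 1\leq j\leq2^{m\beta_m}\}.\]
For $1\leq j\leq2^m$, the number $2^m+j-1$ lies outside $\Delta$ if and only if $j>2^{mq(m,k)}$ for some $k$. Hence $\N\setminus\Delta$ is recursively enumerable.

Let $N(n)=|\Delta\cap[1,n]|$. The interval $[2^m,2^{m+1})$ contains between $\frac12 2^{m\beta_m}$ and $2^{m\beta_m}$ elements of $\Delta$. It follows that
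\[\limsup_{n\to\infty}\frac{\log N(n)}{\log n}=\beta.\]

Consider the recursively presented algebra
\[A=\langle x,y\mid yx^ky=0\ (k\notin\Delta),\quad yx^iyx^jy=0\ (i,j\geq0)\rangle.\]
It has a basis consisting of the words $x^i$, $x^iyx^j$, and $x^iyx^kyx^j$ with $k\in\Delta$. For $n\geq1$ we obtain
\[g_A(n)\leq(n+1)^2(N(n)+2),\qquad g_A(3n+2)\geq n^2N(n).\]
So $GK\dim A=2+\beta$.
\end{proof}

\begin{proof}[Proof of Theorem 6.1]
The implication $(1)\Rightarrow(2)$ follows from Lemmas \ref{Lfp} and \ref{Lstgrowth}.

Assume (2), and let $g$ be the growth function of the Lie algebra with respect to the generators of its presentation. By Lemma \ref{Leasy} (2), there is a computable function $G$ with $g(m)=\min_kG(m,k)$. Namely, $G(m,k)$ is the least upper bound on $g(m)$ found in $k$ steps of the enumeration, starting from the number of monomials of length $\leq m$. For $m\geq2$, compute a rational number $q(m,k)$ within $1/m$ of $\log G(m,k)/\log m$. Then $\inf_kq(m,k)$ is within $1/m$ of $\log g(m)/\log m$, and (3) follows.

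Assume (3). Write $\alpha=14+s+\beta$ with $s\in\N$ and $0\leq\beta<1$. Let $A$ be the algebra that Lemma \ref{Lbeta} provides for $\beta$. The polynomial algebra $A[t_1,\dots,t_s]$ is finitely generated and recursively presented, and has Gelfand-Kirillov dimension $2+s+\beta$. By Theorem 4.1, it embeds in a finitely presented algebra of Gelfand-Kirillov dimension $14+s+\beta=\alpha$. This proves (1).
\end{proof}

\begin{remark*}
We do not claim that the exponent $12$ in Theorem 4.1 is the least possible. Our construction says nothing about the dimensions between $2$ and $14$.
\end{remark*}

\end{document}
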